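\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S\arabic{lemma}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\calF}{\mathcal F}

\title{Randomised query complexity of monotone\\ linear-invariant properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of adaptive queries needed to decide a property of subsets of $\Fq^m$ that is invariant under invertible linear maps. For monotone properties of graphs, the Yao--Karp conjecture asserts that randomisation saves at most a constant factor over reading the whole input. We prove its counterpart for linear-invariant properties, up to a subpolynomial factor. For fixed $q$, every nonconstant monotone linear-invariant property of the $N=q^m-1$ nonzero vectors requires $N^{1-o(1)}$ queries, even with bounded error. This exponent is optimal and improves the previous value of $2/3$. The proof shows that an algorithm unlikely to discover any small planted set has an almost constant acceptance probability on random inputs. We obtain this by stopping each term of a Fourier expansion once a prescribed rank has been discovered, and then conditioning on successively less noisy copies of the input. The method also gives $N^{8/11-o(1)}$ for every nonconstant monotone function with a doubly transitive symmetry group. The conjecture for graphs remains open.
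\end{abstract}

\section{Introduction}
Given a set of points in a finite vector space, we may want to know whether it contains a line or meets every subspace of a given dimension. In coding theory, we may ask whether a Reed--Muller codeword can be recovered from its values on the set. These properties are monotone, since adding points preserves them. They are also linear-invariant, since they do not depend on the choice of basis. Linear-invariant properties are the usual algebraic counterpart of graph properties, with changes of basis in place of relabellings of vertices \citep{ks}. A basic question is how many of the $N$ points an algorithm must inspect to decide such a property.

For deterministic algorithms, symmetry and monotonicity often force the whole input to be read. \citet{rv} proved this for every nonconstant monotone function with a transitive symmetry group and a prime-power number of variables. Randomised algorithms can do much better under transitivity alone, as the balanced AND--OR tree can be evaluated with $O(N^{0.754})$ expected queries \citep{snir,sw}. The Yao--Karp conjecture asserts that the richer symmetry of graphs prevents such savings, so that a nonconstant monotone property of $n$-vertex graphs needs $\Omega(n^2)$ queries. Following \citet{yao}, \citet{king}, \citet{hajnal} and \citet{ck}, the best published bound is $\Omega(n^{3/2})$, due to \citet{sunwang}.

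These arguments rely on large sets of vertices that can be permuted freely. The linear group offers no comparable freedom, since it has only $\exp\{O(\log^2N)\}$ elements. To our knowledge, the best exponent for linear-invariant properties has been the one that holds for all transitive groups. This is the bound $\Omega(N^{2/3})$ of \citet{osss}, obtained by combining their variance inequality with an influence bound of \citet{os}. The same bound has been the best available for doubly transitive groups.

Improving it on random inputs requires more than knowing that each coordinate is unlikely to be queried. That condition implies sensitivity to noise \citep{ss}, but it does not prevent an algorithm from computing a balanced function. \citet{bsw} give examples in which each coordinate is queried with probability $N^{-1/2+o(1)}$, or $N^{-1/3+o(1)}$ for a monotone function. Their algorithms follow paths encoded in the input, and independent runs merge once their paths meet. A coordinate that is rarely queried on average can then be queried almost surely on a particular input.

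We show that this cannot happen when small planted sets are hard to discover. We first bound the effect of tilting the input law by the square of a low-degree polynomial. Each Fourier term is stopped when the algorithm has discovered a part of it with prescribed rank. The resulting inequality involves only planted sets of bounded size, and its simplest case is the inequality of \citet{ss}. Replacing side information by a few fixed coordinates is also the idea behind presampling \citep{unruh}, and tracking the Fourier support during a computation is reminiscent of the compressed oracle of \citet{zhandry}. We then use the inequality to show that planted sets remain hard to discover given a noisy copy of the input. Repeating this step gives a localisation scheme in the sense of \citet{ce}, which reveals the input without appreciably changing the probability of acceptance.

For fixed $q$, it follows that every nonconstant monotone linear-invariant property requires $N^{1-o(1)}$ randomised queries. The same holds for affine-invariant properties. A single localisation step raises the exponent for all doubly transitive groups from $2/3$ to $8/11$. We do not improve the bound for graphs, for a reason given in Section~\ref{sec:discussion}. Complete proofs are in the Supplementary Material, which follows that section.

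\section{Properties and query histories}\label{sec:framework}
\subsection{Algorithms and product measures}
Let $V$ be a set of $N$ coordinates and $x\in\{0,1\}^V$ the input. A decision tree queries distinct coordinates $e_1,\ldots,e_\tau$, each chosen from the earlier answers, and returns $h\in\{0,1\}$. Its depth is the largest value of $\tau$. Write $Q_t=\{e_1,\ldots,e_{\min(t,\tau)}\}$ and $Q=Q_\tau$. A randomised algorithm is a decision tree drawn independently of the input, and its acceptance probability is
\[
 F(x)=\pr(h=1\mid x).
\]
For $f:\{0,1\}^V\to\{0,1\}$, let $R(f)$ be the least $T$ for which some randomised algorithm makes at most $T$ queries and has $|F(x)-f(x)|\le1/3$ for every $x$. By truncation, a zero-error algorithm makes at least $R(f)/3$ expected queries on some input. We take monotone to mean increasing.

For a product measure $\pi$ with $\pi_e=\pr(x_e=1)\in(0,1)$, define
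\[
 \chi_e(x)=\frac{x_e-\pi_e}{\{\pi_e(1-\pi_e)\}^{1/2}},
 \qquad \chi_S=\prod_{e\in S}\chi_e .
\]
Every real function has an orthonormal expansion $g=\sum_S\widehat g(S)\chi_S$. Its degree is the largest $|S|$ with $\widehat g(S)\ne0$. We call $\pi$ $\kappa$-regular if $N^{-\kappa}\le\pi_e\le1-N^{-\kappa}$ for all $e$, in which case $\chi_e^2\le N^\kappa$. The measure with every $\pi_e=p$ is denoted by $\mu_p$. Probabilities and expectations are over both the input and the tree unless stated otherwise.

\subsection{Discovery of planted sets}
An algorithm that has found two vectors can query their sum at once. The difficulty of finding a set should therefore be measured by its rank. Throughout, $\rk$ is the rank function of a loopless matroid on $V$ such that, for a fixed integer $q\ge2$,
\begin{equation}\label{eq:rank}
 |A|\le q^{\rk(A)}\qquad(A\subseteq V).
\end{equation}
We need only two examples. The first is linear rank on $V=\Fq^m\setminus\{0\}$. The second is $\rk(A)=|A|$ on an arbitrary set, with $q=2$.

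\begin{definition}
For a given algorithm and product measure $\pi$, the discovery probability at rank $j\ge1$ is
\[
 \theta_j(\pi)=\max\bigl\{\pr(A\subseteq Q\mid x_A=a):
 \rk(A)=j,\ a\in\{0,1\}^A\bigr\},
\]
with $\theta_j(\pi)=0$ if no set has rank $j$. We write $\theta_j$ when $\pi$ is understood.
\end{definition}

The maximum over $a$ allows the planted values to attract the algorithm's attention. If it queries a fraction $\delta$ of the coordinates and can find each independent element only by chance, then $\theta_j$ is of order $\delta^j$. In Section~\ref{sec:bounds} we verify this for algorithms run in a random basis. We first show that such bounds persist under conditioning on most of the input.

\section{Discovery under side information}\label{sec:method}
\subsection{Stopping a Fourier expansion}
Side information changes the law of the input. Suppose the new density is proportional to $g^2$, where $g$ has degree at most $D$. For a fixed rank $K$, assign to each Fourier set $S$ the discovery time
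\begin{equation}\label{eq:time}
 \sigma_S=\inf\{t:\rk(S\cap Q_t)=K\},
\end{equation}
with $\inf\varnothing=\infty$. In a term with $\sigma_S=\infty$, only boundedly many coordinates are queried, by~\eqref{eq:rank}. For the remaining terms we need to follow the algorithm only until $\sigma_S$.

\begin{theorem}[Low-degree tilting]\label{thm:tilt}
Fix $q$, $\kappa$, $B>0$ and integers $j,K\ge1$. There is a constant $C$, depending only on these, such that the following holds for all large $N$. For every algorithm, $\kappa$-regular $\pi$, set $H$ of rank $j$, integer $1\le D\le N$ and function $g$ of degree at most $D$,
\begin{equation}\label{eq:tilt}
 E\{I(H\subseteq Q)g^2\}\le(\log N)^C
 \left(\sum_{i=0}^{K-1}D^i\theta_{j+i}+D^{K+1}\theta_K+N^{-B}\right)E(g^2),
\end{equation}
where $I(\cdot)$ is the indicator function. Moreover,
\begin{equation}\label{eq:ss}
 \sum_{1\le|S|\le D}\widehat F(S)^2\le D^2\theta_1 .
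\end{equation}
\end{theorem}

Inequality~\eqref{eq:ss} is the summed form of the bound of \citet{ss}, which we recover by taking $K=1$. Inequality~\eqref{eq:tilt} is accurate enough for rare events. If $\theta_i$ is of order $\delta^i$ and $D\le\delta^{-1/3}$, then $K=2j$ makes the bracket of order $\delta^j$ for large $B$. The tilt thus raises the bound on the chance of discovering $H$ by only a logarithmic factor. Sections~S1--S2 of the Supplementary Material give the proof.

\subsection{Conditioning on a noisy copy}
For $0<s<1$ and $y\in\{0,1\}^V$, let $\pi^y$ be the product measure with
\[
 \pi^y_e=(1-s)y_e+s\pi_e .
\]
A draw from $\pi^y$ is obtained from $y$ by resampling each coordinate from $\pi$ with probability $s$. If $y\sim\pi$ and $x\sim\pi^y$, the pair $(x,y)$ is exchangeable. Write $P_s\varphi(y)=E_{\pi^y}(\varphi)$, so that $P_s\chi_S=(1-s)^{|S|}\chi_S$.

We bound $\theta_j(\pi^y)$ through high moments in $y$. To apply Theorem~\ref{thm:tilt} to these moments, we need powers of $P_s\varphi$ to be close to low-degree polynomials.

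\begin{proposition}[Powers of a smoothed function]\label{prop:powers}
Let $\varphi:\{0,1\}^V\to[0,1]$, let $r\ge1$ be an integer and put $w=(P_s\varphi)^r$. Then
\[
 \sum_S(1+2s/r)^{|S|}\,\widehat w(S)^2\le1 .
\]
\end{proposition}

The bound does not depend on the marginals of $\pi$. This matters because repeated conditioning makes them very small or very close to one. For $\varepsilon\in(0,1)$, we now set
\begin{equation}\label{eq:parameters}
 \delta=N^{-\varepsilon},\qquad D=\lfloor\delta^{-1/3}\rfloor,
 \qquad s=\delta^{1/3}(\log N)^2 .
\end{equation}

\begin{proposition}[Stability of discovery probabilities]\label{prop:step}
Fix $q$, $\kappa$, $\varepsilon\in(0,1)$, $\gamma>0$ and an integer $J\ge1$. For all large $N$, the following holds for every algorithm, $\kappa$-regular $\pi$ and $\Lambda\ge1$. If
\[
 \theta_j(\pi)\le\Lambda\delta^j\qquad(1\le j\le3J-1),
\]
then, with probability at least $1-1/N$ over $y\sim\pi$,
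\[
 \theta_j(\pi^y)\le\Lambda N^\gamma\delta^j\qquad(1\le j\le J).
\]
\end{proposition}

One step reduces the remaining randomness by a power of $N$ and shortens the range of controlled ranks by a factor of three. A bounded number of steps therefore suffices to reveal the input, however many rounds of adaptivity the algorithm uses. Sections~S3--S4 of the Supplementary Material prove the two propositions.

\section{Lower bounds}\label{sec:bounds}
\subsection{Concentration of the acceptance probability}
By~\eqref{eq:ss}, a conditioning step changes the mean of $F$ very little as long as $\theta_1$ is small. Proposition~\ref{prop:step} keeps $\theta_1$ small throughout.

\begin{theorem}[Concentration]\label{thm:concentration}
Fix $q$, $\kappa$, $\Lambda\ge1$ and $\varepsilon\in(0,1)$, and let $t=\lceil7/\varepsilon\rceil$. For all large $N$, if $\pi$ is $\kappa$-regular and an algorithm satisfies
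\[
 \theta_j(\pi)\le\Lambda N^{-\varepsilon j}\qquad(1\le j\le3^t),
\]
then $\var_\pi(F)\le N^{-\varepsilon/4}$.
\end{theorem}

The hypothesis concerns only sets of bounded size and involves no symmetry. Section~S5 of the Supplementary Material gives the proof.

\subsection{Linear-invariant properties}
Let a group $\Gamma$ act on $V$, and write $(x\circ\rho)_v=x_{\rho(v)}$ for $\rho\in\Gamma$. A function is invariant if $f(x\circ\rho)=f(x)$ for all $x$ and $\rho$. The symmetrisation of an algorithm draws $\rho$ uniformly from $\Gamma$ and runs the algorithm on $x\circ\rho$.

\begin{proposition}[Discovery under symmetry]\label{prop:base}
Consider the symmetrisation of an algorithm making at most $\delta N$ queries, and let $0<p<1$.
\begin{enumerate}
\item[(i)] If $V=\Fq^m\setminus\{0\}$, $\Gamma=\mathrm{GL}_m(\Fq)$ and $\rk$ is linear rank, then $\theta_j(\mu_p)\le(2q^j\delta)^j$ for all $j\ge1$.
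\item[(ii)] If $\Gamma$ is doubly transitive and $\rk(A)=|A|$, then $\theta_1(\mu_p)\le\delta$ and $\theta_2(\mu_p)\le4\delta^2$.
\end{enumerate}
\end{proposition}

Part~(i) supplies the hypothesis of Theorem~\ref{thm:concentration} at every fixed rank. We obtain a conclusion for all linear-invariant properties, whether monotone or not.

\begin{theorem}[Correlation with linear-invariant properties]\label{thm:linear}
Fix a prime power $q$ and $\varepsilon\in(0,1)$, and let $V=\Fq^m\setminus\{0\}$ with $m$ large. If $f:\{0,1\}^V\to\{0,1\}$ is invariant under $\mathrm{GL}_m(\Fq)$, $h$ is computed by a decision tree of depth at most $N^{1-\varepsilon}$, and $N^{-2}\le p\le1-N^{-2}$, then
\[
 |\cov_{\mu_p}(f,h)|\le N^{-\varepsilon/8}.
\]
\end{theorem}

A nonconstant monotone property has probability one half at some $p$ in this range. This gives our main result.

\begin{corollary}[Query complexity of linear-invariant properties]\label{cor:main}
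For every prime power $q$ and $\varepsilon>0$ there is $m_0$ such that, for $m\ge m_0$, every nonconstant monotone linear-invariant property $f$ of subsets of $\Fq^m\setminus\{0\}$ satisfies
\[
 R(f)\ge(q^m-1)^{1-\varepsilon}.
\]
The same bound holds for nonconstant monotone affine-invariant properties of subsets of $\Fq^m$.
\end{corollary}

Since reading the whole input always suffices, the exponent cannot be improved. Section~S6 of the Supplementary Material proves these three statements.

\subsection{Doubly transitive properties}
Double transitivity controls only the first two ranks. This permits one application of Proposition~\ref{prop:step}, after which we apply the inequality of \citet{osss} under the conditional measure.

\begin{theorem}[Query complexity under double transitivity]\label{thm:double}
For every $\varepsilon>0$ and all large $N$, every nonconstant monotone $f:\{0,1\}^V\to\{0,1\}$ invariant under a doubly transitive group satisfies $R(f)\ge N^{8/11-\varepsilon}$.
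\end{theorem}

The gain over $N^{2/3}$ arises because conditioning multiplies the total influence by a factor of order $s$, while leaving the bound on query probabilities almost unchanged. Section~S7 of the Supplementary Material gives the proof.

\section{Discussion}\label{sec:discussion}
Over a fixed finite field, randomisation gives no polynomial saving for any nonconstant monotone linear-invariant property. The hard input distribution is simply the product measure at the threshold of the property. Symmetry enters only through the chance of discovering a bounded planted set.

Our bound falls short of $\Omega(N)$. The number of ranks used in Theorem~\ref{thm:concentration} is exponential in $1/\varepsilon$, so the $o(1)$ term in the exponent decays very slowly. We also keep $q$ fixed, because the proof of Theorem~\ref{thm:tilt} needs sets of bounded rank to have bounded size.

The same requirement separates our setting from that of graphs. An algorithm may choose a fraction $\delta$ of the vertices and query every pair containing one of them. It then discovers a planted star with probability at least $\delta$, however many edges the star has. The hypothesis of Theorem~\ref{thm:concentration} fails for this algorithm, and an application to the Yao--Karp conjecture would need a separate treatment of such vertices.

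\section*{Supplementary material}
Constants in this supplement depend only on the parameters declared fixed in the statement being proved. Let $\calF_t$ be the $\sigma$-field generated by the first $t$ answers of a given tree. Given $\calF_t$, the unqueried coordinates are independent with their original laws. Put
\[
 w_A=\prod_{e\in A}(1+\chi_e^2).
\]
Since $E(w_A)=2^{|A|}$, conditioning on $x_{A'}$ shows that, for any algorithm and nonempty $A'$,
\begin{equation}\label{eq:weight}
 E\{w_AI(A'\subseteq Q)\}\le2^{|A|}\theta_{\rk(A')}\qquad(A\subseteq A').
\end{equation}

\subsection*{S1. Polynomials of bounded degree in the queried coordinates}
\begin{lemma}\label{lem:chaos}
Fix $\kappa$, $B>0$ and an integer $a\ge1$. There is $C$ such that the following holds for all large $N$. For every decision tree, $\kappa$-regular $\pi$, real coefficients $c_A$ vanishing for $|A|>a$, event $\mathcal E$ and random index $\sigma\in\{0,\ldots,N\}$,
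\[
 E\biggl\{I(\mathcal E)\Bigl(\sum_{A\subseteq Q_\sigma}c_A\chi_A\Bigr)^2\biggr\}
 \le(\log N)^C\sum_Ac_A^2\bigl[E\{w_AI(\mathcal E,\,A\subseteq Q)\}+N^{-B}\bigr].
\]
\end{lemma}

\begin{proof}
We begin with a standard self-normalised bound \citep[see][]{bt}. Let $Z_t=\sum_{i\le t}d_i$ be a martingale and $W_t=\sum_{i\le t}\{d_i^2+E(d_i^2\mid\calF_{i-1})\}$. The inequality $\exp(z-z^2/2)\le1+z+z^2/2$ shows that $\exp(\lambda Z_t-\lambda^2W_t/2)$ is a supermartingale for every real $\lambda$.

Suppose $W_N\le N^b$ for a constant $b$. Put $v=N^{-b}$, $\ell=(\log N)^2$ and $\lambda_i=\{\ell/(2^iv)\}^{1/2}$. Apply the maximal inequality with $\lambda=\pm\lambda_i$ for the $O(\log N)$ integers $i\ge0$ satisfying $2^iv\le N^b+v$. Outside an event of probability $O(e^{-\ell}\log N)$, we have $|Z_t|\le\ell/\lambda_i+\lambda_iW_t/2$ for all these $i$ and all $t$. Choosing $i$ with $2^iv\le W_t+v<2^{i+1}v$ gives
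\begin{equation}\label{eq:self}
 Z_t^2\le4\ell(W_t+v)\qquad(0\le t\le N).
\end{equation}

Now normalise so that $\sum_Ac_A^2=1$, and for $R\subseteq V$ define
\[
 M_t^R=\sum_{A\subseteq Q_t\setminus R}c_{R\cup A}\chi_A .
\]
Classifying each nonempty $A$ by its last queried element gives
\[
 M_t^R-c_R=\sum_{i\le\min(t,\tau)}I(e_i\notin R)\,\chi_{e_i}M_{i-1}^{R\cup\{e_i\}}.
\]
This is a martingale, and its associated process is
\[
 W_t^R=\sum_{i\le\min(t,\tau)}I(e_i\notin R)(1+\chi_{e_i}^2)\bigl(M_{i-1}^{R\cup\{e_i\}}\bigr)^2 .
\]
By regularity, all these quantities are bounded by a fixed power of $N$. Choose $b$ so large that $W_N^R\le N^b$ for all $R$ and $v\sum_{|A|\le a}w_A\le N^{-B}$.

Apply~\eqref{eq:self} to the at most $(N+1)^a$ sets with $|R|\le a$. Outside an event whose probability is smaller than every power of $N$,
\[
 (M_t^R)^2\le8\ell\,(c_R^2+v+W_t^R)
\]
for all such $R$ and all $t$. When $|R|=a$ we have $W_t^R=0$. Downward induction on $|R|$, again classifying sets by their last queried element, yields
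\[
 (M_t^R)^2\le(8\ell)^{a+1-|R|}
 \sum_{\substack{A\subseteq Q_t\setminus R\\|A|\le a-|R|}}(c_{R\cup A}^2+v)w_A .
\]
Take $R=\varnothing$ and $t=\sigma$, multiply by $I(\mathcal E)$ and integrate. The exceptional event contributes at most $N^{-B}$, because $M_t^\varnothing$ is polynomially bounded.
\end{proof}

\subsection*{S2. Proof of Theorem~\ref{thm:tilt}}
Fix the tree for the moment. With $\sigma_S$ as in~\eqref{eq:time}, write $g=g_0+g_1$, where
\[
 g_0=\sum_S\widehat g(S)\chi_SI(\sigma_S=\infty),\qquad
 g_1=\sum_S\widehat g(S)\chi_SI(\sigma_S<\infty).
\]
The left side of~\eqref{eq:tilt} is at most $2E\{I(H\subseteq Q)g_0^2\}+2E(g_1^2)$. We use Lemma~\ref{lem:chaos} with $a=q^K$ and with $B'=B+a+3$ in place of $B$, and we write $L$ for its logarithmic factor.

\medskip\noindent\emph{Terms that are never stopped.}
Split $S$ into $A=S\cap Q$ and $R=S\setminus Q$, and put
\[
 c_A^R=\widehat g(R\cup A)\,I\{A\cap R=\varnothing,\ \rk(A)<K\}.
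\]
By~\eqref{eq:rank}, these coefficients vanish for $|A|>a$. Given the complete query history, the functions $\chi_R$ with $R\cap Q=\varnothing$ are orthonormal. Hence
\[
 E(g_0^2\mid\calF_N)\le\sum_R\Bigl(\sum_{A\subseteq Q}c_A^R\chi_A\Bigr)^2 .
\]
Apply Lemma~\ref{lem:chaos} for each $R$ with $\mathcal E=\{H\subseteq Q\}$, average over the tree and use~\eqref{eq:weight}. This gives
\[
 E\{I(H\subseteq Q)g_0^2\}\le L\sum_S\widehat g(S)^2
 \sum_{\substack{A\subseteq S\\ \rk(A)<K}}\bigl(2^a\theta_{\rk(A\cup H)}+N^{-B'}\bigr).
\]
Here $\rk(A\cup H)=j+i$ for some $0\le i<K$. Such a set $A$ lies in the span of $H$ and $i$ elements of $S$, so there are at most $D^i2^{q^{j+i}}$ choices. There are at most $(N+1)^a$ choices in total. This part is therefore bounded by the first and third terms of~\eqref{eq:tilt}.

\medskip\noindent\emph{Stopped terms.}
We have $\sigma_S=t$ exactly when $t\le\tau$, $e_t\in S$, and the set $A=S\cap Q_{t-1}$ satisfies $\rk(A)=K-1$ and $\rk(A\cup\{e_t\})=K$. For $e\in R$, put
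\[
 c_A^{R,e}=\widehat g(R\cup A)\,
 I\{A\cap R=\varnothing,\ \rk(A)=K-1,\ \rk(A\cup\{e\})=K\}.
\]
Grouping by $t$ and by the size $k$ of $R=S\setminus Q_{t-1}$ gives $g_1=\sum_{k=1}^D\sum_{t=1}^NX_{t,k}$, where
\[
 X_{t,k}=I(t\le\tau)\sum_{\substack{R\cap Q_{t-1}=\varnothing\\ e_t\in R,\ |R|=k}}
 \chi_R\sum_{A\subseteq Q_{t-1}}c_A^{R,e_t}\chi_A .
\]
For fixed $k$ these variables are orthogonal. To see this, let $t<t'$ and condition on $\calF_{t'-1}$. As a function of the unqueried coordinates, $X_{t',k}$ is a combination of characters of size exactly $k$. In contrast, $X_{t,k}$ has degree at most $k-1$, because $e_t$ has been queried.

We apply the Cauchy--Schwarz inequality over $k$, this orthogonality over $t$, and the orthonormality of the $\chi_R$ given $\calF_{t-1}$. The result is
\begin{equation}\label{eq:stopped}
 E(g_1^2)\le D\sum_{k,t}E(X_{t,k}^2)
 \le D\sum_R\sum_{e\in R}
 E\biggl\{I(e\in Q)\Bigl(\sum_{A\subseteq Q_{\nu(e)}}c_A^{R,e}\chi_A\Bigr)^2\biggr\},
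\end{equation}
where $\nu(e)$ is the number of queries made before $e$, with $\nu(e)=0$ if $e\notin Q$. Apply Lemma~\ref{lem:chaos}, average over the tree and use~\eqref{eq:weight} to obtain
\[
 E(g_1^2)\le DL\sum_S\widehat g(S)^2\sum_{(A,e)}\bigl(2^a\theta_K+N^{-B'}\bigr).
\]
The inner sum is over $A\subseteq S$ and $e\in S$ with $\rk(A)=K-1$ and $\rk(A\cup\{e\})=K$. The number of such pairs is at most $2^aD^K$, and also at most $(N+1)^{a+1}$. This part is bounded by the second and third terms of~\eqref{eq:tilt}, which proves that inequality.

\medskip\noindent\emph{The case $K=1$.}
Take $g=\sum_{1\le|S|\le D}\widehat F(S)\chi_S$ and $K=1$. Only $A=\varnothing$ contributes to~\eqref{eq:stopped}, so $E(g_1^2)\le D^2\theta_1E(g^2)$ after averaging over the tree. Also, $g_0$ involves only nonempty sets disjoint from $Q$, so $E(hg_0)=0$. Thus
\[
 E(g^2)=E(Fg)=E(hg_1)\le\{D^2\theta_1E(g^2)\}^{1/2},
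\]
which is~\eqref{eq:ss}. \qed

\subsection*{S3. Proof of Proposition~\ref{prop:powers}}
Let $y\oplus A$ denote $y$ with the coordinates in $A$ flipped. Put $\Delta_e\psi(y)=\psi(y\oplus\{e\})-\psi(y)$ and $\Delta_S=\prod_{e\in S}\Delta_e$. Let $b_e(y)$ equal $\pi_e$ if $y_e=0$ and $1-\pi_e$ if $y_e=1$, and let $b_S=\prod_{e\in S}b_e$. Define
\[
 \mathcal N_z(\psi;y)=\sum_Sz^{|S|}b_S(y)\{\Delta_S\psi(y)\}^2 .
\]
The function $(\Delta_S\psi)^2$ does not depend on $y_S$, and its mean is $\sum_{R\supseteq S}\widehat\psi(R)^2/\prod_{e\in S}\pi_e(1-\pi_e)$. Since $E(b_e)=2\pi_e(1-\pi_e)$,
\begin{equation}\label{eq:average}
 E\{\mathcal N_z(\psi;y)\}=\sum_R(1+2z)^{|R|}\widehat\psi(R)^2 .
\end{equation}

Let $u=P_s\varphi$ and let $\Phi$ be the multilinear extension of $\varphi$. Flipping $y_e$ changes $\pi_e^y$ by $\pm(1-s)$. Hence $|\Delta_Su(y)|=(1-s)^{|S|}|\partial_S\Phi|$, with the derivative evaluated at $(\pi_e^y)_{e\in V}$. Under $\pi^y$, the variance of $x_e$ is $sb_e(1-sb_e)\ge sb_e(1-s)^2$. Parseval's identity under $\pi^y$ therefore gives, for every $y$,
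\begin{equation}\label{eq:pointwise}
 \mathcal N_s(u;y)\le\sum_S(\partial_S\Phi)^2\prod_{e\in S}sb_e(1-sb_e)
 =E_{\pi^y}(\varphi^2)\le1 .
\end{equation}

The discrete product rule states that
\[
 \Delta_S(u^r)(y)=\sum_{(A_1,\ldots,A_r)}\prod_{i=1}^r\Delta_{A_i}u(y^{(i)}),
 \qquad y^{(i)}=y\oplus(A_1\cup\cdots\cup A_{i-1}),
\]
where the sum is over the $r^{|S|}$ ordered partitions of $S$ into possibly empty parts. Disjointness gives $b_{A_i}(y)=b_{A_i}(y^{(i)})$. By the Cauchy--Schwarz inequality,
\[
 \mathcal N_{s/r}(u^r;y)\le\sum_{A_1,\ldots,A_r\text{ disjoint}}\
 \prod_{i=1}^rs^{|A_i|}b_{A_i}(y^{(i)})\{\Delta_{A_i}u(y^{(i)})\}^2 .
\]
Sum over $A_r,A_{r-1},\ldots,A_1$ in turn and use~\eqref{eq:pointwise} each time. The right side is at most one, and~\eqref{eq:average} completes the proof. \qed

\subsection*{S4. Proof of Proposition~\ref{prop:step}}
Fix a set $H$ of rank $j$, where $1\le j\le J$, and values $a\in\{0,1\}^H$. Let $\varphi(x)$ be the probability, over the tree, that $H\subseteq Q$ when the input is $x$ with $x_H$ replaced by $a$. Then $\varphi$ does not depend on $x_H$, and
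\[
 u(y)=P_s\varphi(y)=\pr_{\pi^y}(H\subseteq Q\mid x_H=a).
\]

Suppose $g$ has degree at most $D/2$ and does not depend on $x_H$. The function $g\,I(x_H=a)/\pi(x_H=a)^{1/2}$ has the same second moment as $g$. Its degree is at most $D/2+q^J\le D$. Apply Theorem~\ref{thm:tilt} to it with $K=2j$ and $B=J$. Only ranks up to $3j-1$ occur, and
\[
 D^i\delta^{j+i}\le\delta^j,\qquad
 D^{2j+1}\delta^{2j}\le\delta^{(4j-1)/3}\le\delta^j,\qquad N^{-J}\le\delta^j .
\]
Thus, for a constant $C'\ge0$ depending only on $q$, $\kappa$ and $J$,
\begin{equation}\label{eq:operator}
 E(\varphi g^2)\le M E(g^2),\qquad M=(\log N)^{C'}\Lambda\delta^j .
\end{equation}

Let $r$ be a fixed integer, to be chosen below. Take $g$ to be the part of $u^r$ of degree at most $D/2$, which does not depend on the coordinates in $H$. Since $sD\ge(\log N)^2/2$, Proposition~\ref{prop:powers} gives
\[
 E\{(u^r-g)^2\}\le(1+2s/r)^{-D/2}\le\eta,\qquad
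 \eta=\exp\{-(\log N)^2/(4r)\}.
\]
For the exchangeable pair $(x,y)$ of Section~\ref{sec:method},
\[
 E(u^{2r+1})=E\{\varphi(x)u(y)^{2r}\}\le2E\{\varphi(x)g(y)^2\}+2\eta .
\]
Generate $y$ from $x$ by resampling, and condition on the resampled coordinates and their new values. Then $x$ still has law $\pi$, while $g(y)$ is a function of $x$ of degree at most $D/2$ that does not depend on $x_H$. Applying~\eqref{eq:operator} and averaging gives
\[
 E\{\varphi(x)g(y)^2\}\le ME(g^2)\le ME(u^{2r}).
\]
The norm $X=\{E(u^{2r+1})\}^{1/(2r+1)}$ consequently satisfies $X^{2r+1}\le2MX^{2r}+2\eta$. If $X>4M$, this implies $X^{2r+1}\le4\eta$. That is impossible for large $N$, since $M\ge N^{-J}$. Hence $X\le4M$, and Markov's inequality gives
\[
 \pr\{u(y)>\Lambda N^\gamma\delta^j\}\le\{4(\log N)^{C'}N^{-\gamma}\}^{2r+1}.
\]
By~\eqref{eq:rank}, there are at most $(2N+1)^{q^J}$ pairs $(H,a)$. Choose $r$ with $(2r+1)\gamma\ge q^J+2$ and take a union bound. The required size of $N$ does not depend on $\Lambda$. \qed

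\subsection*{S5. Proof of Theorem~\ref{thm:concentration}}
Use the parameters in~\eqref{eq:parameters} and put $\gamma=\varepsilon/(24t)$. Starting from $\pi^{(0)}=\pi$, draw $y_i\sim\pi^{(i)}$ and set $\pi^{(i+1)}=(\pi^{(i)})^{y_i}$. Since $s\ge1/N$, the measure $\pi^{(i)}$ is $(\kappa+i)$-regular. By Proposition~\ref{prop:step} and induction, with probability at least $1-i/N$,
\begin{equation}\label{eq:good}
 \theta_j(\pi^{(i)})\le\Lambda N^{i\gamma}\delta^j\qquad(1\le j\le3^{t-i}).
\end{equation}

For any product measure $\pi$, the law of total variance and~\eqref{eq:ss} give
\begin{align}
 \var_\pi(F)&=\var_\pi(P_sF)+E\{\var_{\pi^y}(F)\},\label{eq:total}\\
 \var_\pi(P_sF)&\le D^2\theta_1(\pi)+(1-s)^{2D}.\label{eq:increment}
\end{align}
Here $(1-s)^{2D}\le1/N$ for large $N$. A direct calculation also gives
\begin{equation}\label{eq:shrink}
 E\{\pi_e^y(1-\pi_e^y)\}=\{1-(1-s)^2\}\pi_e(1-\pi_e)\le2s\,\pi_e(1-\pi_e).
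\end{equation}
Since $0\le F\le1$, the Efron--Stein inequality bounds $\var_\pi(F)$ by $\sum_e\pi_e(1-\pi_e)$. It follows that
\[
 E\{\var_{\pi^{(t)}}(F)\}\le N(2s)^t\le N^{-4/3+o(1)}.
\]
Iterate~\eqref{eq:total}, using~\eqref{eq:increment} when~\eqref{eq:good} holds and the bound one otherwise. We obtain
\[
 \var_\pi(F)\le t\{\Lambda N^{t\gamma}\delta^{1/3}+(t+1)/N\}+N^{-4/3+o(1)}
 =O(N^{-7\varepsilon/24}),
\]
which is at most $N^{-\varepsilon/4}$ for large $N$. \qed

\subsection*{S6. Proofs of Proposition~\ref{prop:base}, Theorem~\ref{thm:linear} and Corollary~\ref{cor:main}}
\begin{proof}[Proof of Proposition~\ref{prop:base}]
We may assume that the original algorithm is a single tree of depth at most $T=\delta N$.

For~(i), fix $A$ of rank $j$ and condition on $x_A=a$. Put $\iota=\rho^{-1}$. The input $x\circ\rho$ seen by the tree can be generated by drawing $z\sim\mu_p$ independently of $\iota$ and overwriting the coordinate $\iota(v)$ with $a_v$ for each $v\in A$. Condition on $z$.

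Suppose the tree queries all of $\iota(A)$. List the elements of $A$ in the order in which their images are queried, and retain each element that is outside the span of its predecessors. This gives an ordered basis $(v_1,\ldots,v_j)$ of the span of $A$. There are at most $|A|^j\le q^{j^2}$ possible bases.

Fix one of them, and let $U_i$ be the span of $v_1,\ldots,v_{i-1}$. Let $B_i$ be the set queried by the tree when $z$ is overwritten only on $\iota(A\cap U_i)$. Then $|B_i|\le T$, and by linearity $B_i$ is determined by $\iota(v_1),\ldots,\iota(v_{i-1})$. If the fixed basis occurs, this run agrees with the actual run up to the first query in $\iota(A\setminus U_i)$. That query is $\iota(v_i)$, so $\iota(v_i)\in B_i$ for every $i$. Given the earlier images, $\iota(v_i)$ is uniform on $q^m-q^{i-1}\ge N/2$ vectors. The basis therefore occurs with probability at most $(2\delta)^j$, and summing over bases proves~(i).

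For~(ii), the event $\{e\in Q\}$ does not depend on $x_e$. By transitivity its probability is at most $T/N=\delta$. Next, let $\mathcal E_{e,e'}$ be the event that $e$ is queried and $e'$ is queried later. This event does not depend on $x_{e'}$. Given $x_e$, its probability is the same for all $e'\ne e$, by invariance under the stabiliser of $e$. These $N-1$ probabilities sum to at most $T\pr(e\in Q)\le T\delta$. Allowing for both orders gives $\theta_2\le2T\delta/(N-1)\le4\delta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $F$ be the acceptance probability of the symmetrised tree. Since $f$ and $\mu_p$ are invariant, $\cov(f,h)=\cov(f,F)$. By Proposition~\ref{prop:base}(i), Theorem~\ref{thm:concentration} applies with $\kappa=2$ and with $\Lambda$ depending only on $q$ and $\varepsilon$. Hence $|\cov(f,F)|\le\var(F)^{1/2}\le N^{-\varepsilon/8}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
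Assume $\varepsilon<1$ and choose $p$ with $E_{\mu_p}(f)=1/2$. The all-zero input is rejected and the all-one input is accepted, so $Np\ge1/2$ and $N(1-p)\ge1/2$. An algorithm with error at most $1/3$ has
\[
 \cov(f,F)=\tfrac14\{E(F\mid f=1)-E(F\mid f=0)\}\ge\tfrac1{12}.
\]
One of its trees therefore has covariance at least $1/12$ with $f$. For large $m$, Theorem~\ref{thm:linear} shows that this tree has depth greater than $N^{1-\varepsilon}$.

A nonconstant affine-invariant property is not a function of $x_0$ alone. Fixing $x_0$ to a suitable value thus leaves a nonconstant monotone linear-invariant property, and this restriction cannot increase $R(f)$.
\end{proof}

\subsection*{S7. Proof of Theorem~\ref{thm:double}}
Call $e$ pivotal if flipping $x_e$ changes $f$, and put $\Inf_e^\pi(f)=2\pi_e(1-\pi_e)\pi(e\text{ is pivotal})$. We use the two-function inequality of \citet{osss}. For every product measure $\pi$, every $\{0,1\}$-valued $f$ and every decision tree with output $h\in\{0,1\}$, it gives
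\begin{equation}\label{eq:osss}
 \cov_\pi(f,h)\le\sum_e\pr_\pi(e\in Q)\Inf_e^\pi(f).
\end{equation}
By averaging over trees, the same inequality holds with $F$ in place of $h$.

Suppose $R(f)\le N^{8/11-2\beta}$ for a small fixed $\beta>0$ and arbitrarily large $N$. Take the majority of $O(\log N)$ runs and symmetrise. The resulting algorithm makes at most $T=N^{8/11-\beta}$ queries and has $|F-f|\le1/N$ everywhere. Choose $\pi=\mu_p$ with $E(f)=1/2$, which is $2$-regular as in the preceding proof. Use~\eqref{eq:parameters} with $\delta=T/N=N^{-3/11-\beta}$.

We first bound the total influence as in \citet{os}. By monotonicity,
\[
 \sum_e\Inf_e^\pi(f)=2E\Bigl\{f\sum_e(x_e-p)\Bigr\}
 \le2E\Bigl\{h\sum_{e\in Q}(x_e-p)\Bigr\}+2\le T^{1/2}+2 .
\]
The first inequality holds because unqueried coordinates are conditionally centred. The second holds because the queried sum is a martingale with second moment at most $T/4$.

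Under $\pi^y$, the probability that $e$ is pivotal does not depend on $y_e$, and its mean is the corresponding probability under $\pi$. Hence~\eqref{eq:shrink} gives
\[
 E\Bigl\{\sum_e\Inf_e^{\pi^y}(f)\Bigr\}\le2s(T^{1/2}+2).
\]
By Proposition~\ref{prop:base}(ii), we may apply Proposition~\ref{prop:step} with $J=1$, $\Lambda=4$ and $\gamma=\beta$. Thus $\theta_1(\pi^y)\le4N^\beta\delta$ with probability at least $1-1/N$. Also, $\var(P_sF)\le\delta^{1/3}+1/N=o(1)$ by~\eqref{eq:increment}. The law of total covariance and~\eqref{eq:osss} now give
\begin{align*}
 \tfrac14-\tfrac1N\le\cov(f,F)
 &=\cov(P_sf,P_sF)+E\{\cov_{\pi^y}(f,F)\}\\
 &\le o(1)+8N^\beta\delta s(T^{1/2}+2).
\end{align*}
The last term is $O\{N^{\beta+1/2}\delta^{11/6}(\log N)^2\}=O\{N^{-5\beta/6}(\log N)^2\}$, which tends to zero. This is a contradiction. \qed

\end{document}
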